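\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\bU}{{\mathbb U}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
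\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Module structure in BBW theory]{The module structure in Bott-Borel-Weil theory for the general linear Lie superalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cohomology groups of Bott-Borel-Weil (BBW) theory for $\gl(m|n)$ as modules, for every Borel subalgebra, every integral weight and every degree. Each of them is given as a representation of the quiver of its block, by an explicit basis and explicit matrices with entries $0,\pm1$. The vertices of the quiver carry subspaces of exterior algebras generated by caps, and the arrows act by Berezin integrals. As a consequence, the generalised Kac modules for all Borel subalgebras are multiplicity free, and we obtain their submodule lattices. We also show that the higher cohomology groups need not be direct sums of multiplicity free modules.
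\end{abstract}

\maketitle

\noindent\textbf{MSC 2020:} 17B10, 17B55, 14M30, 16G20\\
\textbf{Keywords:} Bott-Borel-Weil theory, flag supervariety, generalised Kac module, cap diagram, Koszul duality

\section{Introduction}

The problem of extending the theorem of Bott, Borel and Weil to flag supervarieties goes back to Manin, see \cite{Sam}. Penkov solved it for typical weights in \cite{Pe}. For algebras of type I with the distinguished Borel subalgebra, all non-zero cohomology groups are Kac modules, see \cite[\S6.3]{Co}. Far from the walls of the Weyl chambers the cohomology lives in a single degree \cite{PS}. Serganova \cite{Se} and Gruson and Serganova \cite{GS} solved the character problem by computing composition multiplicities for dominant weights on certain super Grassmannians. More recent work treats the structure sheaf \cite{GGNW,SS,SS2}, certain bundles on super Grassmannians \cite{Sam}, and large weights \cite{GN}. The general problem is described as largely open in \cite{SS2}; a recent survey is \cite{GrN}.

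Coulembier \cite{Co} asked for the structure of the cohomology groups as $\fg$-modules, for arbitrary weights and Borel subalgebras. He showed that this is a finer question than that of their characters. Already for generic weights, a cohomology group has the character of a highest weight module without having to be one. He found a simple quotient in that case, and he determined the modules for $\mathfrak{osp}(m|2)$ and the exceptional algebras with distinguished Borel subalgebra.

We answer this question completely for $\fg=\gl(m|n)$. A finite dimensional module can be described by a representation of the quiver of its block, whose vertices are the cap diagrams of Brundan and Stroppel \cite{BS4}. Theorem \ref{main} writes down this representation for every cohomology group of every homogeneous line bundle on every $G/B$. There is no condition on dominance, genericness or atypicality. The description holds for all Borel subalgebras simultaneously. It therefore determines the submodules, tops, socles and direct summands of these modules, and the morphisms between any two of them. By \cite[Theorem 3.2(i)]{Co}, it also covers the parabolic subalgebras with even Levi subalgebra. We do not treat the other basic classical Lie superalgebras.

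We draw several conclusions. Every finite dimensional highest weight module, for any Borel subalgebra, is multiplicity free, and we give the submodule lattices of the universal ones. In the generic region we obtain the whole submodule lattice, which completes \cite[Theorem 7.1]{Co} for $\gl(m|n)$. Close to the walls new phenomena appear: an indecomposable summand of a cohomology group can have a non-simple top, and it can contain a simple module twice.

The proof induces from a parabolic subgroup whose Levi subgroup is the product of a torus and $GL(1|1)^r$, where $r$ is the atypicality. Such subgroups play a central role in \cite{BKN,GGNW}. The correspondence of \cite{BGG} turns a projective $\fg$-module into a complex of modules over a polynomial ring. We compute its homology with translation functors, in the manner of \cite{Br,GS}, and find complete intersections cut out by elementary symmetric polynomials. The Koszul grading of Brundan, Losev and Webster \cite{BLW} shows that the complex is formal, by the usual purity argument. The main step is then to identify the extensions between these complete intersections which correspond to the arrows of the quiver. The relations in Definition \ref{defsys} also occur in Webster's tensor product algebras \cite{We}, and the final formulae resemble odd Khovanov homology \cite{ORS}; we use neither theory.

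Section \ref{secprel} fixes notation and Section \ref{secmain} states the main theorem. Section \ref{secref} translates BBW theory into commutative algebra. Sections \ref{secproj} and \ref{secarr} deal with the vertices and the arrows of the quiver respectively, and together they prove the theorem. Section \ref{secapp} contains the applications. Two elementary lemmata are proved in Appendix \ref{app}.

\section{Preliminaries}\label{secprel}

\subsection{Borel subalgebras and words}
Let $G=GL(m|n)$ over $\C$, with Lie superalgebra $\fg$, diagonal Cartan subalgebra $\fh$ and natural module $V$. All weights have integer coordinates. As in \cite{BS4}, the parity of a weight vector is required to be the sum of the odd coordinates of its weight. We write $\cO$ for the BGG category and $\cF$ for its subcategory of finite dimensional modules.

A Borel subalgebra $\fb$ consists of the upper triangular matrices for some ordered homogeneous basis of $V$. Put $\sigma_j=+1$ if the $j$th basis vector is even and $\sigma_j=-1$ if it is odd. We encode $\fb$ together with a weight $\mu=(\mu_1,\dots,\mu_{m+n})$ in the \emph{word}
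\[
w=c_1^{\sigma_1}\cdots c_{m+n}^{\sigma_{m+n}},\qquad c_j=\sigma_j\mu_j-\sum_{i<j}\sigma_i+\hf(1-\sigma_j),
\]
in the letters $c^+,c^-$ with $c\in\Z$. Up to a common constant, $c_j=(\mu+\rho,\varepsilon_j)$. Following \cite{Co,GS}, we set
\[
\Gamma_k(w)=H^k(G/B,G\times_B\C_{-\mu})^\ast .
\]
The module $\Gamma_0(w)$ is the largest finite dimensional quotient of the Verma module, which is the \emph{generalised Kac module} $K^{(\fb)}_\mu$ of \cite{Co}. We also put
\[
\ell(w)=\#\{i<j\mid\sigma_i=\sigma_j,\ \sigma_ic_i<\sigma_jc_j\}+\hf\#\{i<j\mid\sigma_i=\sigma_j,\ c_i=c_j\}.
\]

We call the integers \emph{sites}. For a site $c$, let $w_c$ be the subword formed by the letters $c^\pm$. The word $w$ is \emph{alternating} if the signs alternate in every $w_c$. In that case, let $\gamma(c)\in\{0,\pm1\}$ be the sum of the signs in $w_c$, let $2k_c+|\gamma(c)|$ be the length of $w_c$, and let $\epsilon_c$ be its last sign. Put $r=\sum_ck_c$. The sites with $\gamma(c)\ne0$ form the \emph{core}. A site with $\gamma(c)=0$ and $k_c>0$ is \emph{marked}. It \emph{points} to the right if $\epsilon_c=1$ and to the left if $\epsilon_c=-1$. The function $\gamma$ determines the central character, and all $\Gamma_k(w)$ lie in the corresponding block $\cF_\gamma$, which has atypicality $r$.

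\subsection{Cap diagrams and the quiver of a block}\label{ssquiver}
We recall some results from \cite{BS1,BS4}; for the quiver see also \cite{MS}. A \emph{cap diagram} $\lambda$ for $\gamma$ is a set of $r$ disjoint, non-crossing caps $(a,b)$ joining non-core sites, such that every non-core site under a cap is an endpoint of a cap. The remaining non-core sites are \emph{rays}. We write $n_C$ for the number of caps strictly under the cap $C$.

Cap diagrams label the simple modules $L_\lambda$ of $\cF_\gamma$. Take the letters $c^{\gamma(c)}$ for $c$ in the core, and $a^+,a^-$ for each left endpoint $a$. Write the positive letters in decreasing order, followed by the negative letters in increasing order. For this word, $\Gamma_0$ is the Kac module $K_\lambda$, with top $L_\lambda$. If the negative letters are put first, $\Gamma_0$ is the dual Kac module $K_\lambda^\vee$. In both cases the higher $\Gamma_k$ vanish. The projective cover $P_\lambda$ of $L_\lambda$ in $\cF$ is also its injective hull.

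The first extension group between two simple modules has dimension one if their diagrams are \emph{adjacent}, and vanishes otherwise. There are two kinds of adjacent pairs $\{\lambda,\nu\}$, where $a<b<c<d$.
\begin{itemize}
\item A \emph{saddle}: $\lambda$ contains $C_1=(a,b)$ and $C_2=(c,d)$, while $\nu$ contains $C_3=(b,c)$ and $C_4=(a,d)$. All other caps agree.
\item A \emph{slide}: $\lambda$ contains $(c,d)$ and $\nu$ contains $(b,c)$. All other caps agree.
\end{itemize}
In both cases $L_\nu$ occurs in the second radical layer of $K_\lambda$.

The quiver of $\cF_\gamma$ has an arrow $\alpha\to\beta$ for each ordered adjacent pair. Choose for each arrow a morphism $p_{\alpha\beta}:P_\beta\to P_\alpha$ which is \emph{irreducible}, meaning that its image is not contained in $\mathrm{rad}^2P_\alpha$. A module $M$ then yields a representation of the quiver, with spaces
\[
M_\lambda=\Hom_G(M,P_\lambda)^\ast,\qquad \dim M_\lambda=[M:L_\lambda].
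\]
This identifies $\cF_\gamma$ with a full subcategory of the representations of the quiver, closed under subquotients.

Let $Q_{\alpha\beta}$ be the two-term complex given by $p_{\alpha\beta}$. The diagram basis of \cite{BS1} shows that $\Hom_G(P_\beta,P_\alpha)$ is a cyclic $\End_G(P_\alpha)$-module. So up to isomorphism $Q_{\alpha\beta}$ does not depend on the choice of $p_{\alpha\beta}$.

\subsection{Translation functors}\label{sstrans}
Let $F_i$ be the summand of $-\otimes V$ which raises $\gamma(i+1)$ and lowers $\gamma(i)$ by one, and let $E_i$ be its biadjoint. We need the following facts from \cite[\S2]{BS4}.
\begin{enumerate}
\item[(T1)] If exactly one of $i,i+1$ is in the core, then one of $E_i,F_i$ is an equivalence onto the block in which these two sites are interchanged. It acts on cap diagrams by interchanging the two sites.
\item[(T2)] Let $(i,i+1)$ be a cap of $\lambda$, and let $\lambda'$ be obtained by turning its endpoints into core sites, with $\gamma(i)=-1$ and $\gamma(i+1)=1$. Then $F_iL_\lambda\cong L_{\lambda'}$, $F_iK_\lambda\cong K_{\lambda'}$ and $E_iP_{\lambda'}\cong P_\lambda$.
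\end{enumerate}
If $(i,i+1)$ belongs to both $\alpha$ and $\beta$, then also $E_iQ_{\alpha'\beta'}\cong Q_{\alpha\beta}$. Indeed, a non-split extension $M$ of $L_\alpha$ by $L_\beta$ is a quotient of a Kac module, or dual to one. So $F_iM$ is non-split by (T2). Hence $E_i(p_{\alpha'\beta'})$ acts non-trivially on $M$, and is therefore irreducible.

\section{The cohomology groups as modules}\label{secmain}

Fix an alternating word $w$. For a cap $C=(a,b)$ of a cap diagram $\lambda$, put
\[
\delta_C=\hf(k_a+k_b-1)+\sum_{a<c<b}k_c-n_C .
\]
The cap is \emph{inward} if $a$ points right or $b$ points left. It is \emph{outward} if $a$ points left or $b$ points right. It is \emph{free} if neither endpoint is marked. We call $\lambda$ \emph{admissible} if $\delta_C\ge0$ for all its caps and no cap is both inward and outward.

We attach to each cap $C$ an anticommuting variable $\zeta_C$, with left derivative $\partial_C$. For a set $A$ of caps, $\zeta_A$ is the product of the $\zeta_C$ with $C\in A$, ordered by left endpoints. For a saddle we abbreviate the index $C_j$ to $j$.

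\begin{definition}\label{defN}
The representation $N(w)$ of the quiver of $\cF_\gamma$ is defined as follows. If $\lambda$ is not admissible, then $N_\lambda(w)=0$. If it is, $N_\lambda(w)$ has as basis the monomials $\zeta_A$, where $A\subset\lambda$ contains all outward caps and no inward cap. We call these monomials \emph{allowed}, write $\pr$ for the projection which deletes all other monomials, and set
\begin{equation}\label{eqdeg}
\deg\zeta_A=\ell(w)+\sum_{C\in\lambda\setminus A}\delta_C-\sum_{C\in A}\delta_C .
\end{equation}
Between admissible diagrams the arrows act in the following way.
\begin{itemize}
\item For a slide, $\alpha\to\beta$ acts by $v\mapsto\pr\partial_Cv$, where $C$ is the cap of $\alpha$ which is not in $\beta$.
\item For a saddle, let $\cD$ be the set of caps $D$ of $\lambda$ with endpoints in $[a,d]$ and $\delta_D=\delta_4$. Put
\[
\kappa=\zeta_4-\sum_D\zeta_D,
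\]
where the sum is over those $D\in\cD$ which do not lie strictly under a free cap in $\cD$. Then
\[
\nu\to\lambda:\ v\mapsto\pr\partial_3\partial_4(\kappa v),\qquad\quad
\lambda\to\nu:\ v\mapsto\pr\partial_1\partial_2(\kappa v).
\]
\end{itemize}
We write $N^k(w)$ for the span of the allowed monomials of degree $k$.
\end{definition}

Our main result is the following. It includes the assertion that the arrows preserve the degree.

\begin{theorem}\label{main}
(i) If $w$ is not alternating, then $\Gamma_k(w)=0$ for all $k$.

(ii) In each block $\cF_\gamma$, the morphisms $p_{\alpha\beta}$ can be chosen such that
\[
\Gamma_k(w)\cong N^k(w)
\]
for all $k$ and all alternating words $w$ belonging to $\gamma$.
\end{theorem}

\begin{example}
(i) The word $0^+0^-0^+$ corresponds to the structure sheaf on a flag supervariety of $GL(2|1)$. The only admissible diagram is the free cap $(-1,1)$, with $\delta=\ell(w)=\hf$. So $\Gamma_0\cong\Gamma_1\cong\C$.

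(ii) For $w=0^+0^-2^-2^+$ there are five admissible diagrams, all contributing in degree $1$. The radical layers of $\Gamma_1(w)$ are
\[
\begin{array}{c}
\{(-1,2),(0,1)\}\qquad\{(0,3),(1,2)\}\\
\{(-1,0),(1,2)\}\qquad\{(0,1),(2,3)\}\\
\{(-1,0),(2,3)\}
\end{array}
\]
and all six arrows from one layer to the next are non-zero. This module is indecomposable and its top is not simple.
\end{example}

We record some consequences of the inequalities $\delta_C\geq0$.

\begin{lemma}\label{lemadm}
If $\delta_C\ge0$ for all $C\in\lambda$, then no ray is marked and $\sum_{a<c<b}k_c\ge n_C$ for each cap $C=(a,b)$. Otherwise $\lambda$ has a free cap with $\delta_C=-\hf$.
\end{lemma}
\begin{proof}
The integer $s_C=\sum_{a\le c\le b}k_c-n_C-1$ equals $\delta_C+\hf(k_a+k_b-1)$, so $\delta_C\ge0$ implies $s_C\ge0$. Now $\sum_{a<c<b}k_c-n_C$ is at least the sum of the $s_D$ over the maximal caps $D$ under $C$. This gives the inequality, and shows that a minimal cap with $\delta_C<0$ is free with $\delta_C=-\hf$. Finally, the sum of the $s_C$ over the maximal caps of $\lambda$ is $-\sum k_c$, summed over the sites outside these caps.
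\end{proof}

\section{A reformulation of Bott-Borel-Weil theory}\label{secref}

\subsection{The induction product}
For a parabolic subgroup $P$ and a bounded complex $X$ of finite dimensional $P$-modules, let $\Gamma(G/P,X)$ be the dual of $R\Gamma(G/P,G\times_PX^\ast)$. This functor is left adjoint to restriction. For complexes $X$ and $X'$ of modules over $GL(m_1|n_1)$ and $GL(m_2|n_2)$, put
\[
X\circ X'=\Gamma\big(G/P,\ X\boxtimes(X'\otimes\Ber^{m_1-n_1})\big),
\]
where $P$ is block upper triangular in $G=GL(m_1+m_2|n_1+n_2)$. By transitivity of induction, this product is associative. A letter is a character of $GL(1|0)$ or $GL(0|1)$. The product of the letters of $w$ is a complex with homology $\Gamma_k(w)$, which we again denote by $w$.

The tensor identity has two consequences. Firstly, $F_i(X\circ X')$ is an extension of $X\circ F_iX'$ and $F_iX\circ X'$, naturally in $X$ and $X'$, and likewise for $E_i$. Secondly, a class in $H^\bullet(G)=\Ext^\bullet_G(\C,\C)$ acts on a product in the same way as its restriction to the Levi subgroup acts through the factors.

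Fix an order of the core letters $c^{\gamma(c)}$, and denote the resulting word also by $\gamma$. For an alternating word $w$ put
\[
w^0=\gamma X_1\cdots X_r,
\]
where the list $X_1,\dots,X_r$ contains the word $c^{-\epsilon_c}c^{\epsilon_c}$ exactly $k_c$ times, in increasing order of $c$. The next lemma is the method of even and odd reflections, see \cite{Pe} and \cite[\S6]{Co}. It proves Theorem \ref{main}(i).

\begin{lemma}\label{lemsort}
If $w$ is not alternating, then $w\cong0$. Otherwise $w\cong w^0[\ell(w)-\ell(w^0)]$.
\end{lemma}
\begin{proof}
For $a\ne b$, the words $a^+b^-$ and $b^-a^+$ give the same simple $GL(1|1)$-module. Cohomology on $\bP^1$ gives $a^\sigma a^\sigma\cong0$, and $a^\sigma b^\sigma\cong b^\sigma a^\sigma[1]$ if $\sigma a<\sigma b$. Hence $w[-\ell(w)]$ depends only on the subwords $w_c$, and we can make any $w_c$ consecutive.
\end{proof}

For $x\in\Z+\hf$, let $U_x^{(k)}$ be the character $\Ber^{x-1/2}$ of $GL(k|k)$, and put $U_x=U^{(1)}_x$. The $GL(1|1)$-module $c^{-\epsilon}c^{\epsilon}$ is a non-split extension with top $U_{c-\epsilon/2}$ and socle $U_{c+\epsilon/2}$. We have $E_iU_x=F_iU_x=0$ unless $x=i+\hf$.

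By \cite{BKN}, $H^\bullet(GL(1|1))=\C[y]$ with $y$ of degree $2$, and restriction to $GL(1|1)^k$ identifies $H^\bullet(GL(k|k))$ with the symmetric polynomials $R_k^{\fS_k}$ in $R_k=\C[y_1,\dots,y_k]$. If a graded ring $H$ acts on a complex $Z$ in the derived category and $M$ is a free graded $H$-module of finite rank, then $M\otimes_HZ$ is a direct sum of shifts of $Z$, functorial in $M$.

\begin{lemma}\label{lemprod}
Up to shifts, there are isomorphisms
\begin{enumerate}
\item[(i)] $c^\pm\circ U_x\cong U_x\circ c^\pm$, commuting with $y$;
\item[(ii)] $U_x^{\circ k}\cong R_k\otimes_{R_k^{\fS_k}}U_x^{(k)}$, commuting with $R_k$;
\item[(iii)] $F_iU^{(k)}_{x}\cong(i+1)^+\circ i^-\circ U^{(k-1)}_{x}$, for $x=i+\hf$ and $k\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Each side is dual to the cohomology of a line bundle on $\bP^{1|1}$. So it is concentrated in one degree, where it is a symmetric power of $V$ or $V^\ast$, twisted by a character. (For $c^-$, first reverse the parity of $V$.) These modules are simple, and the Euler characteristics of the two sides are opposite by \cite[Proposition 1]{GS}. The isomorphism commutes with $y$, since $y$ is the restriction of a class in $H^2(G)$.

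(ii) After twisting we can assume $x=\hf$. By \cite[Theorem 1.2(a)]{SS}, the cohomology of the structure sheaf of the Grassmannian of $(k-1|k-1)$-planes in $\C^{k|k}$ is a trivial module, concentrated in even degrees. Since $H^\bullet(GL(k|k))$ is even, induction on $k$ shows that $U_x^{\circ k}$ is a direct sum of shifts of $\C$. On such sums, $\Hom^\bullet(-,\C)$ is a fully faithful functor to graded $R_k^{\fS_k}$-modules. By adjunction it sends $U_x^{\circ k}$ to $H^\bullet(P)=R_k$. The claim follows because the dual of $R_k$ over $R_k^{\fS_k}$ is a free $R_k$-module of rank one.

(iii) We can assume $i=0$, so that the left-hand side is $V$. The right-hand side is dual to the cohomology of the pull-back of $\cO(1)$ along a fibration over $\bP^{k-1|k}$ with fibre $\bP^{k-1|k-1}$. The sheaves $\cO(-j)$ on $\bP^{k-1}$ are acyclic for $0<j<k$. Hence the structure sheaf of the fibre has cohomology $\C$, and $\cO(1)$ on the base has cohomology $V^\ast$.
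\end{proof}

\subsection{Systems and cubes}
Fix the block $\cF_\gamma$, and put $R=R_r$ and $\fm=(y_1,\dots,y_r)$. A \emph{configuration} is a sequence $x=(x_1\le\dots\le x_r)$ in $\Z+\hf$, whose entries we call \emph{points}. A \emph{move} passes from one configuration to another by changing one $x_i$ by $\pm1$, so that this point crosses a site. A move across a core site $c$ is called \emph{outward} if its direction is $-\gamma(c)$, and \emph{inward} otherwise.

\begin{definition}\label{defsys}
A \emph{system} $M$ consists of a graded $R$-module $M(x)$ for each configuration and an $R$-linear map of degree one for each move. Moves of different points commute, and a move of the $i$th point followed by its reverse is multiplication by $y_i$.
\end{definition}

A \emph{cube} consists of a configuration $z$, a set $J\subset\{1,\dots,r\}$ of \emph{moving points}, and for each $i\in J$ a move of the $i$th point which ends in $z$. These moves have to cross distinct non-core sites. The \emph{vertices} of the cube are the configurations $z^I$, for $I\subset J$, obtained from $z$ by undoing the moves in $I$. For a system $M$, we form the Koszul complex
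\[
\Kos M=\bigoplus_{I\subset\{1,\dots,r\}}M(z^{I\cap J}),
\]
in which the $i$th map is the $i$th move if $i\in J$, and $y_i$ otherwise. The summand $I$ has homological degree $t=|I|$. The internal degree $g$ is shifted on the summands $I\neq\emptyset$ so that the differential preserves it. The functor $\Kos$ is exact and extends to the derived category of systems.

The \emph{cube of $w$} is defined as follows. If $X_i=c^{-\epsilon_c}c^{\epsilon_c}$, then $z_i=c+\epsilon_c/2$. For each marked site $c$, exactly one of its $k_c$ points is moving: the first if $\epsilon_c=1$ and the last if $\epsilon_c=-1$. This point crosses $c$ in the direction in which $c$ points. We write $\Kos_w$ for the corresponding functor.

Finally, for a bounded complex $Q$ of projective modules in $\cF_\gamma$, we define the $R$-modules
\[
\Phi_Q(x)=\bigoplus_k\Hom(\bU(x),Q[k])^\ast,\qquad\text{where}\quad \bU(x)=\gamma\circ U_{x_1}\circ\dots\circ U_{x_r}.
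\]

\begin{proposition}\label{propref}
For a suitable choice of the $p_{\alpha\beta}$, there are complexes of systems $\Psi_\lambda$ and chain maps $\psi_{\alpha\beta}:\Psi_\alpha\to\Psi_\beta$, each of which lowers $t$ and $g$ by the same integer, with the following properties.
\begin{enumerate}
\item[(i)] As $R$-modules, the total homology of $\Psi_\lambda(x)$ is $\Phi_{P_\lambda}(x)$, and that of the cone of $\psi_{\alpha\beta}$ is $\Phi_{Q_{\alpha\beta}}(x)$. Outward moves across core sites act bijectively on both.
\item[(ii)] For every alternating $w$ belonging to $\gamma$, we have
\[
\Gamma_k(w^0)_\lambda\cong\bigoplus_{t-g=k}H_t(\Kos_w\Psi_\lambda)_g,
\]
and the arrow $\alpha\to\beta$ is induced by $\psi_{\alpha\beta}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $P$ be the parabolic subgroup which defines $\bU(x)$. Its Levi subalgebra $\fl$ is the sum of a torus and $\gl(1|1)^{\oplus r}$. Let $\cL$ be the block of $\fl$ which contains the inducing characters. We denote these characters by $U_x$, where for now $x\in(\Z+\hf)^r$ need not be increasing. The odd root vectors $\eta_i^\pm$ of $\fl$ anticommute on $\cL$. So $\cL$ is the category of finite dimensional $(\Z+\hf)^r$-graded modules over the exterior algebra on the $\eta_i^\pm$. Let $\sB$ be its basic algebra, with idempotents $e_x$.

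Since $\fl_{\bar0}=\fh$, extensions of $P$-modules are computed by relative cohomology for $(\fp,\fh)$. Extensions in $\cO$ are computed by relative cohomology for $(\fg,\fh)$, see the proof of \cite[Theorem 3.2]{Co}. Adjunction therefore gives
\begin{equation}\label{eqadj}
\Hom_{D(\cF)}(\Gamma(G/P,X),Q)\cong\Hom_{D(\cO)}(\Ind^{\fg}_{\fp}X,Q),
\end{equation}
naturally in $X\in D^b(\cL)$ and $Q$.

Next we introduce a grading. Fix a Borel subalgebra in $\fp$. By \cite[\S5]{BLW}, our block of $\cO$ is the category of finite dimensional modules over a locally unital basic algebra $\sA$ with a standard Koszul grading. This means that Verma modules have linear projective resolutions and dual Verma modules have linear injective resolutions. Choose a central element of $\fl$ with positive integer eigenvalues on the nilradical of $\fp$. Let $\cO'$ be the Serre subcategory on which its eigenvalues do not exceed its value on $\cL$, and let $\sA'$ be the corresponding graded quotient of $\sA$. The functor $\Ind^{\fg}_{\fp}:\cL\to\cO'$ is fully faithful. It has an exact right adjoint, given by a weight space for the centre of $\fl$. So it preserves indecomposable projectives, and we obtain $\sB\cong e\sA'e$ and $\Ind^{\fg}_{\fp}\cong\sA'e\otimes_{\sB}-$, where $e=\sum e_x$. In particular $\sB$ is graded.

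The functor $M\mapsto eM$ preserves $\Ext^1$ from Verma modules induced from $\cL$, and dually it preserves $\Ext^1$ into their duals. These groups detect all extensions between simple objects of $\cL$. By linearity of the resolutions, each $\eta_i^\pm e_x$ is thus congruent, modulo the square of the radical, to an element of degree one. So $\sB$ is isomorphic to its associated graded algebra for the radical filtration, and the new generators satisfy the same exterior relations. We use them from now on. This changes neither the classes in $\Ext^1$ dual to the generators, nor the modules $X_1\boxtimes\dots\boxtimes X_r$. Indeed, each of the latter is the largest quotient of an indecomposable projective module with a prescribed set of composition factors.

Let $S$ be the polynomial ring on variables $\xi_i^\pm$ dual to the $\eta_i^\pm$. Let $T_x$ be the Koszul resolution of $U_x$, which is the tensor product of the exterior algebra with the graded dual of $S$, see \cite{BGG}. The $\xi_i^\pm$ act as commuting chain maps between the $T_x$, changing $x_i$ by $\pm1$. The product $\xi_i^+\xi_i^-$ represents $y_i$, if $y$ is suitably normalised.

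We have $\Hom_{\cO}(M,P_\lambda)^\ast=P_\lambda^\ast\otimes_{\sA}M$, where $P^\ast_\lambda$ is the dual right $\sA$-module. It is an indecomposable projective module for the graded quotient of $\sA$ which corresponds to $\cF$. So it is graded, and we can choose the $p_{\alpha\beta}$ homogeneous. Take graded projective resolutions $\Pi_\lambda$ of $P_\lambda^\ast$ over $\sA$, and put
\[
\Psi_\lambda(x)=\Pi_\lambda\otimes_{\sA}\Ind^{\fg}_{\fp}T_x .
\]
To an element of homological degree $k$ and $\sA$-degree $j$ we assign $t=k-j$ and $g=-j$. The $\xi_i^\pm$ lower both $k$ and $j$ by one, so $\Psi_\lambda$ is a complex of systems. Lifting the $p_{\alpha\beta}$ to the resolutions gives the $\psi_{\alpha\beta}$.

The first claim in (i) follows from \eqref{eqadj}. The cone of a move across $c$ in direction $\epsilon$ is, up to shift, obtained from $\bU(x)$ by replacing one factor by $c^{-\epsilon}c^\epsilon$. If $\epsilon=-\gamma(c)$, we can bring the core letter $c^{\gamma(c)}$ directly in front of this factor, by Lemmata \ref{lemsort} and \ref{lemprod}(i). The product then vanishes, which proves the second claim.

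For (ii), note that $\Kos_wT$ resolves $X_1'\boxtimes\dots\boxtimes X'_r$. Here $X_i'=X_i$ for $i\in J$, and otherwise $X_i'$ is the cone of $y:U_{z_i}[-2]\to U_{z_i}$. As $y$ is the composite of two opposite moves, there is a morphism $X_i'\to X_i$ whose cone is a shift of the reversed word of $X_i$. The cone of $\gamma\circ X_1'\circ\dots\circ X_r'\to w^0$ is therefore built from words in which some of the $X_i$ with $i\notin J$ have been reversed. None of these words is alternating, so the morphism is an isomorphism. Now apply \eqref{eqadj}.
\end{proof}

\section{The systems of projective modules}\label{secproj}

\subsection{Complete intersections}
For a cap $C$ and a configuration $x$, let $Y_C(x)$ be the set of variables $y_i$ such that $x_i$ lies under $C$. Put
\[
d_C(x)=|Y_C(x)|-n_C,\qquad f_C(x)=e_{d_C(x)}(Y_C(x)),
\]
where $e_j$ is the elementary symmetric polynomial, with $e_0=1$ and $e_j=0$ for $j<0$. For a cap diagram $\lambda$, define
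\[
S_\lambda(x)=R/(f_C(x)\mid C\in\lambda),\qquad\Sigma_\lambda=\{x\mid d_C(x)\ge1\text{ for all }C\in\lambda\}.
\]
If $x\notin\Sigma_\lambda$, a minimal cap with $d_C(x)\le0$ has $d_C(x)=0$, so $S_\lambda(x)=0$. If $x\in\Sigma_\lambda$, counting shows that all points lie under caps and that $d_C(x)=1$ for the maximal caps. By Lemma \ref{lemsym} the ideal then contains all symmetric polynomials of positive degree. So the $f_C(x)$ form a regular sequence, and $\dim S_\lambda(x)=\prod_Cd_C(x)$.

A move across an endpoint of $C$ is \emph{outward} if the point leaves $C$ and \emph{inward} if it enters $C$. For an outward move $x'\to x$ of the $i$th point, Lemma \ref{lemsym} gives
\begin{equation}\label{eqcong}
f_C(x')\equiv y_if_C(x)\quad\text{modulo the $f_D(x)$ with $D$ strictly under $C$,}
\end{equation}
and the other generators do not change. Let $1_\lambda(x)$ be the class of $1$. We obtain a system $S_\lambda$ by letting outward moves send $1_\lambda$ to $1_\lambda$ and inward moves send $1_\lambda$ to $y_i1_\lambda$, both at endpoints and at core sites. Moves across rays only connect zero modules. The grading is determined up to a constant $g_\lambda$:
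\begin{equation}\label{eqg}
g(1_\lambda(x))=g_\lambda-\sum_{C\in\lambda}d_C(x)-\sum_i\sum_{c<x_i}\gamma(c).
\end{equation}

\begin{theorem}\label{thmproj}
The homology of $\Psi_\lambda$ is concentrated in one homological degree, and it is isomorphic to the system $S_\lambda$.
\end{theorem}

The proof is by induction on $r$, using the following lemma.

\begin{lemma}\label{lemcap}
Let $C$ be a cap with $n_C=0$. Let $Q=P_\lambda$ with $C\in\lambda$, or $Q=Q_{\alpha\beta}$ with $C\in\alpha\cap\beta$. Put $k=|Y_C(x)|$. If $k=0$, then $\Phi_Q(x)=0$. Otherwise, take $y_j\in Y_C(x)$. Let $Q'$ and $x'$ be obtained by deleting $C$ and $x_j$, in a suitable block of atypicality $r-1$, keeping the relative positions of all other points and non-core sites. Then:
\begin{enumerate}
\item[(i)] $\dim\Phi_Q(x)=k\dim\Phi_{Q'}(x')$;
\item[(ii)] the two modules have the same minimal number of generators;
\item[(iii)] a polynomial $f$ which is symmetric in $Y_C(x)$ kills $\Phi_Q(x)$ if $f|_{y_j=0}$ kills $\Phi_{Q'}(x')$.
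\end{enumerate}
\end{lemma}
\begin{proof}
Let $i$ be the left endpoint of $C$, and suppose first that $i+1$ is in the core. By Proposition \ref{propref}(i), we can move all points at $i+\hf$ across $i+1$ without changing the $R$-module. The equivalence (T1) then acts on $\bU(x)$ by changing one core letter. Repeating this, we can assume that $C=(i,i+1)$.

By Subsection \ref{sstrans} we have $Q\cong E_iQ'$, so we need to compute $F_i\bU(x)$. The functor $F_i$ kills all factors except $U_{i+1/2}^{\circ k}$, which settles the case $k=0$. For $k>0$, Lemma \ref{lemprod} gives, up to shifts,
\[
F_i\bU(x)\cong R\otimes_{R^{\fS_k}}Z,\qquad \bU(x')\cong R'\otimes_{R'^{\fS_{k-1}}}Z .
\]
Here $R'=R/(y_j)$, and $Z$ is obtained from $\bU(x)$ by replacing $U_{i+1/2}^{\circ k}$ by $(i+1)^+\circ i^-\circ U^{(k-1)}_{i+1/2}$. On this factor $H^\bullet(GL(k|k))$ acts through restriction to the Levi subgroup, that is, by setting $y_j=0$. So there is an $R'^{\fS_{k-1}}$-module $M$ with $\Phi_Q(x)\cong R\otimes_{R^{\fS_k}}M$ and $\Phi_{Q'}(x')\cong R'\otimes_{R'^{\fS_{k-1}}}M$. All three claims follow.
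\end{proof}

\begin{proof}[Proof of Theorem \ref{thmproj}]
If $r=0$, the complex $\gamma$ is a shift of $L_\lambda=P_\lambda$. By Lemma \ref{lemcap} and induction, $\Phi_{P_\lambda}(x)$ vanishes for $x\notin\Sigma_\lambda$. For $x\in\Sigma_\lambda$ it is cyclic, of dimension $\prod_Cd_C(x)$, and killed by all $f_C(x)$. So it is isomorphic to $S_\lambda(x)$. Choose generators which are homogeneous for $t$ and $g$.

Consider an outward move $x'\to x$ of the $i$th point, within $\Sigma_\lambda$. We claim that it sends the generator to a non-zero multiple of the generator. At a core site this holds because the move is bijective. At an endpoint, \eqref{eqcong} and regularity of the sequence show that multiplication by $y_i$ embeds $S_\lambda(x)$ into $S_\lambda(x')$. So $y_i\ne0$ in $S_\lambda(x')$. The move and its reverse are given by homogeneous polynomials whose product is $y_i$ in $S_\lambda(x')$, so one of them is a non-zero scalar. It cannot be the reverse move, since $\dim S_\lambda(x)<\dim S_\lambda(x')$. This proves the claim.

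By Lemma \ref{lemconn}, $\Sigma_\lambda$ is connected, so all generators have the same degree $t$. The scalars which we have found satisfy the cocycle condition on each square of moves in $\Sigma_\lambda$, since the square commutes. By Lemma \ref{lemconn} again, we can rescale the generators so that all scalars are $1$. The inward moves are then given by the $y_i$.
\end{proof}

After shifting $t$ and $g$ by the same amount, we identify $\Psi_\lambda$ with $S_\lambda$ in the derived category of systems. This identification is fixed once and for all.

\subsection{Koszul resolutions}\label{sskos}
Consider a cube in which all moving points cross endpoints of $\lambda$. Let $Y_C$ be the set of variables whose points lie under $C$ at every vertex. Put $d_C=|Y_C|-n_C$ and $f_C=e_{d_C}(Y_C)$. For a vertex $x$, let $u_C(x)$ be the product of the variables in $Y_C(x)\setminus Y_C$, of which there are at most two.

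Give the exterior algebra over $R$ on the $\zeta_C$ the differential $\zeta_C\mapsto f_C$. Let $\K_\lambda(x)$ be the $R$-subalgebra generated by the elements
\[
\zeta_C(x)=u_C(x)\zeta_C,\qquad C\in\lambda .
\]
By \eqref{eqcong}, the sequences $(u_C(x)f_C)$ and $(f_C(x))$ differ by a unitriangular matrix. So $\K_\lambda(x)$ is a free resolution of $S_\lambda(x)$. Let outward moves act by inclusion, and inward moves by multiplication by $y_i$. Then $\K_\lambda\to S_\lambda$ commutes with all moves between vertices.

\begin{proposition}\label{propvert}
The homology of $\Kos_wS_\lambda$ vanishes unless $\lambda$ is admissible. In that case it is the quotient of $\K_\lambda(z)$ by $\fm\K_\lambda(z)$ and the monomials $\zeta_A(z)$ which are not allowed. The assignment $\zeta_A\mapsto\zeta_A(z)$ identifies $N^k_\lambda(w)$ with $\Gamma_k(w)_\lambda$.
\end{proposition}
\begin{proof}
For a free cap we have $d_C=\delta_C+\hf$. If some $\delta_C$ is negative, $S_\lambda$ thus vanishes on the cube by Lemma \ref{lemadm}. Otherwise no ray is marked, and we can use $\K_\lambda$.

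Fix $A\subset\lambda$ and consider the free modules $R\zeta_A(x)$. The $i$th map of $\Kos_w$ acts on them by $1$ if the $i$th point leaves a cap not in $A$ or enters a cap in $A$. In all other cases it acts by $y_i$. This part of the complex is therefore a resolution of $\C\zeta_A(z)$ if $A$ contains all outward caps and no inward cap, and it is acyclic otherwise. So $\Kos_w\K_\lambda$ is quasi-isomorphic to the stated quotient. The differential on the quotient vanishes, since $f_C\in\fm$ for free caps.

It remains to compute degrees. By Lemma \ref{lemsort} we can take $w=w^0$. We write $\doteq$ for equality up to a constant which is independent of $w$ and $A$. The element $\zeta_A(z)$ has $t=|A|$ and $g=g(1_\lambda(z))+2\sum_{C\in A}d_C(z)$. By \eqref{eqg},
\[
t-g\doteq\sum_{C\notin A}\big(d_C(z)-\hf\big)-\sum_{C\in A}\big(d_C(z)-\hf\big)+\sum_i\sum_{c<z_i}\gamma(c).
\]
For $C=(a,b)$ we have $d_C(z)-\hf=\delta_C\pm\hf(k_a+k_b)$, with the plus sign if $C\notin A$ and the minus sign if $C\in A$. Any two of the $X_i$ together contribute $1$ to $\ell(w^0)$. Counting the pairs which involve a core letter then gives
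\[
\ell(w^0)\doteq\sum_i\sum_{c<z_i}\gamma(c)-\hf\sum_{c\text{ in the core}}k_c .
\]
Since $\sum_ck_c=r$, we find $t-g\doteq\deg\zeta_A$. For the word of $K_\lambda$ all $\delta_C$ vanish and the cohomology lies in degree $\ell(w)$, so the constant is zero.
\end{proof}

For a system $M$ of finite dimensional modules, put $M^\dagger(x)=\Ext^r_R(M(x),R)$, and let each move act by the transpose of its reverse. This is an exact duality. For $v,v'\in\K_\lambda(x)$, let $\langle v,v'\rangle\in R$ be the coefficient of the top monomial $\zeta_\lambda(x)$ in $vv'$.

\begin{lemma}\label{lemdual}
The system $S_\lambda^\dagger$ is isomorphic to the variant of $S_\lambda$ in which inward and outward are interchanged at the core sites. On every cube as above, this isomorphism is induced by the pairing $\langle\cdot,\cdot\rangle$.
\end{lemma}
\begin{proof}
Self-duality of the Koszul complex on $(f_C(x))$ gives $S_\lambda^\dagger(x)\cong S_\lambda(x)$. This isomorphism is unaffected by a change of generators of determinant one, so on each cube it is induced by the pairing. Under the pairing, the inclusion $\K_\lambda(x')\subset\K_\lambda(x)$ is adjoint to multiplication by $y_i$. As every move across an endpoint occurs in a cube, the isomorphism commutes with these moves. At a core site, the maps $1$ and $y_i$ are their own transposes.
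\end{proof}

\section{Morphisms between projective modules}\label{secarr}

\subsection{Standard extensions}
Let $(\alpha,\beta)$ be either a slide, in any order, or the pair $(\nu,\lambda)$ of a saddle. In the first case let $C$ be the cap of $\alpha$ which is not in $\beta$, and in the second case put $C=C_3$. Consider an extension of systems
\begin{equation}\label{eqext}
0\to S_\beta\to\cE\to S_\alpha\to0,
\end{equation}
where shifts of the gradings are permitted. We call it \emph{standard} if there are a scalar $\theta\ne0$ and lifts $\tilde1(x)\in\cE(x)$ of $1_\alpha(x)$, for all $x$, such that:
\begin{enumerate}
\item[(S1)] outward moves across endpoints of $\alpha$ send $\tilde1$ to $\tilde1$;
\item[(S2)] $f_C(x)\tilde1(x)=\theta\,1_\beta(x)$, and $f_D(x)\tilde1(x)=0$ for $D\in\alpha\setminus\{C\}$.
\end{enumerate}

\begin{theorem}\label{thmarr}
For every arrow, $\psi_{\alpha\beta}$ is the class of an extension $\cE_{\alpha\beta}$ of $S_\alpha$ by $S_\beta$. For a slide, $\cE_{\alpha\beta}$ is standard. For a saddle, $\cE_{\nu\lambda}$ and $\cE_{\lambda\nu}^\dagger$ are standard.
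\end{theorem}

We first locate one non-zero map in each extension, and then we study annihilators.

\begin{lemma}\label{lemkac}
The morphism $\psi_{\alpha\beta}$ lowers $t$ by one, so it defines an extension $\cE_{\alpha\beta}$, with $\cE_{\alpha\beta}(x)\cong\Phi_{Q_{\alpha\beta}}(x)$. There is a move across the site $c$, from $\Sigma_\alpha\setminus\Sigma_\beta$ to $\Sigma_\beta\setminus\Sigma_\alpha$, which acts non-trivially on $\cE_{\alpha\beta}$.
\end{lemma}
\begin{proof}
Write $\{\alpha,\beta\}=\{\lambda,\nu\}$ as in Subsection \ref{ssquiver}. The cubes of $K_\lambda$ and $K_\lambda^\vee$ have the same vertices, with one moving point at each left endpoint of $\lambda$. Every cap $D$ of $\lambda$ or $\nu$ has exactly one of these sites as an endpoint. We have $d_D(x)=1$ if the corresponding point is under $D$, and $d_D(x)=0$ if not. So exactly one vertex $x_\lambda$ lies in $\Sigma_\lambda$, exactly one vertex $x_\nu$ lies in $\Sigma_\nu$, and the two differ by the move across $c$. The differential goes from $x_\lambda$ to $x_\nu$ for $K_\lambda$, and from $x_\nu$ to $x_\lambda$ for $K_\lambda^\vee$.

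The arrow $\lambda\to\nu$ is non-zero on $K_\lambda$, and $\nu\to\lambda$ is non-zero on $K_\lambda^\vee$. By Proposition \ref{propref}(ii), $\psi_{\alpha\beta}$ thus lowers $t$ by one. The arrow is then the connecting homomorphism for $\cE_{\alpha\beta}$, which is the move $x_\alpha\to x_\beta$.
\end{proof}

For the remainder of this subsection, $\cE$ is one of the extensions which Theorem \ref{thmarr} claims to be standard. By Lemma \ref{lemdual} it has the form \eqref{eqext}. It will not matter which direction is outward at a core site.

\begin{lemma}\label{lemann}
For $D\in\alpha\setminus\{C\}$, the polynomial $f_D(x)$ kills $\cE(x)$.
\end{lemma}
\begin{proof}
Duality preserves annihilators. By Lemma \ref{lemcap}(iii) and induction, we can thus assume that $\alpha$ and $\beta$ have no common cap $C'$ with $n_{C'}=0$. For a slide, nothing remains to be proved. For a saddle, all common caps now enclose $[a,d]$.

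Let $x'$ be obtained from $x$ by moving all points under $C_1$ to $b+\hf$. Then $S_\lambda(x')=0$, so $\cE(x')=S_\nu(x')$ is killed by $f_D(x')=f_D(x)$. Move the points back, using at each core site the bijective move or its inverse. This gives an $R$-linear map $\cE(x')\to\cE(x)$. Its image surjects onto $S_\nu(x)$, because the moves across $b$ are outward for $\nu$. So $\cE(x)$ is the sum of this image and $S_\lambda(x)$. Both are killed by $f_D(x)$; for $S_\lambda(x)$ and $D=C_4$, this is Lemma \ref{lemsym}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmarr}]
The words inward and outward refer to $\alpha$. Put $\Sigma=\Sigma_\alpha\cup\Sigma_\beta$ and $\Sigma_0=\Sigma_\beta\setminus\Sigma_\alpha$. For a saddle, we have $d_4(x)=d_1(x)+d_2(x)+d_3(x)-1$. For a slide, let $C'$ be the cap of $\beta$ which is not in $\alpha$. Then $(d_C(x),d_{C'}(x))$ equals $(1,0)$ on $\Sigma_\alpha$ and $(0,1)$ on $\Sigma_\beta$. In both cases it follows that
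\[
\Sigma_0=\{x\in\Sigma_\beta\mid d_C(x)=0\},
\]
and that inward moves across endpoints of $\alpha$ preserve $\Sigma$. It also follows that the difference of the expressions \eqref{eqg} for $\beta$ and $\alpha$ is $2d_C(x)$ plus a constant on $\Sigma$. In the grading of $\cE$ this constant is zero, by Lemma \ref{lemkac}.

For $x\in\Sigma_\alpha$, the module $S_\beta(x)$ thus lies in degrees above that of $1_\alpha(x)$. So $1_\alpha(x)$ has a unique homogeneous lift $\tilde1(x)$, and outward moves within $\Sigma_\alpha$ preserve these lifts. Comparing degrees, we obtain two kinds of scalars.
\begin{itemize}
\item For $x\in\Sigma_\alpha\cap\Sigma_\beta$, we have $f_C(x)\tilde1(x)=\theta(x)1_\beta(x)$.
\item A move from $x'\in\Sigma_\alpha$ to $x\in\Sigma_0$ takes a point out of $C$, across an endpoint $s$. It sends $\tilde1(x')$ to $\theta_s(x)1_\beta(x)$.
\end{itemize}
We show that all these scalars coincide.

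Let $\Sigma_0^p$ be the set of $x\in\Sigma_0$ with exactly $p$ points to the left of $C$. Moves within $\Sigma_0$ preserve $p$. The scalar $\theta_s(x)$ is defined if $x$ has a point next to $s$ outside $C$. The set of such $x\in\Sigma_0^p$ is connected by Lemma \ref{lemconn}. A move within this set commutes with the move across $s$, so $\theta_s$ is constant on it.

For a slide, only $s=c$ occurs. For a saddle, every non-empty $\Sigma_0^p$ contains an $x$ at which both $\theta_b$ and $\theta_c$ are defined. To see this, rearrange the points under $C_1$: put one just to the right of the left endpoint of each cap under $C_1$, and the remaining $d_1(x)\ge1$ points at $b-\hf$. Do the same for $C_2$ and $c+\hf$. Moving one point into $C$ from either side gives a square with three vertices in $\Sigma_\alpha$, so $\theta_b(x)=\theta_c(x)$. We thus obtain a single scalar for each $\Sigma_0^p$, which we denote by $\theta(x)$ for $x\in\Sigma_0^p$.

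Put $\tilde1(x)=\theta(x)1_\beta(x)$ on $\Sigma_0$, and $\tilde1(x)=0$ outside $\Sigma$. Then (S1) holds, and
\begin{equation}\label{eqtheta}
f_C(x)\tilde1(x)=\theta(x)1_\beta(x)\qquad\text{for all }x\in\Sigma_\beta .
\end{equation}
Consider a move within $\Sigma_\beta$. If it does not cross an endpoint of $C$, then it preserves $f_C(x)$, and in the outward direction it preserves both $\tilde1$ and $1_\beta$. So it preserves $\theta$. Suppose instead that the move $x\to x'$ takes the $i$th point into $C$. It sends $\tilde1(x)$ to $y_i\tilde1(x')$. It sends $1_\beta(x)$ to $1_\beta(x')$, as the point leaves a cap of $\beta$. Applying it to \eqref{eqtheta}, and using \eqref{eqcong} and Lemma \ref{lemann}, we get $\theta(x')=\theta(x)$.

Since $\Sigma_\beta$ is connected, $\theta$ is constant. It is non-zero by Lemma \ref{lemkac}. Outside $\Sigma_\beta$ we have $f_C(x)\tilde1(x)\in S_\beta(x)=0$. Together with Lemma \ref{lemann}, this proves (S2).
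\end{proof}

\subsection{Berezin integrals}
We can now compute the action of the arrows on cohomology.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Propositions \ref{propref} and \ref{propvert}, it remains to compute the map on the homology of $\Kos_w$ which is induced by $\cE_{\alpha\beta}$, for admissible $\alpha$ and $\beta$. It suffices to do this up to a non-zero scalar which is independent of $w$, since we can rescale $p_{\alpha\beta}$. We work on the cube of $w$, with the notation of Subsection \ref{sskos}.

Take a standard extension \eqref{eqext}. By (S1), the maps $R\to\cE(x)$ given by $1\mapsto\tilde1(x)$ commute with the moves of $\K_\alpha$. They send $u_D(x)f_D$ to $\theta1_\beta(x)$ if $D=C$, and to zero for the other caps $D$ of $\alpha$. Indeed, this is (S2) at the vertices where $u_D(x)=1$, and the other vertices are reached from these by moving points into $D$. Hence, up to the factor $\theta$ and a universal sign, $\cE$ is represented by any chain map $\phi:\K_\alpha\to\K_\beta[1]$ which commutes with the moves and satisfies
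\begin{equation}\label{eqphi}
\phi(\zeta_C(x))=1,\qquad\phi(\zeta_D(x))=0\quad\text{for }D\ne C .
\end{equation}

\emph{Slides.} We take $\phi=u_C(x)^{-1}\partial_C$, which is the derivative with respect to $\zeta_C(x)$. It commutes with the moves across $c$, because a move which is outward for $\alpha$ is inward for $\beta$. On the quotients in Proposition \ref{propvert} it induces $\pr\partial_C$, as required.

\emph{Saddles.} Let $\cC$ be the set of caps of $\lambda$ with endpoints in $[a,d]$, so $|\cC|=n_{C_4}+1$. Let $x^\ast$ be the vertex at which the moving points at $a$ and $d$, if present, lie outside $C_4$, and every other moving point lies under the cap of $\lambda$ whose endpoint it crosses. By Lemma \ref{lemsym} and \eqref{eqcong}, there are homogeneous $h_D\in R$ with
\begin{equation}\label{eqh}
f_4=\sum_{D\in\cC}h_D\,u_D(x^\ast)f_D .
\end{equation}
In the exterior algebra on all caps of $\lambda$ and $\nu$, the element $\tilde\kappa=\zeta_4-\sum_Dh_D\zeta_D(x^\ast)$ is therefore a cycle. For a vertex $x$, put
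\[
\tilde\kappa(x)=u_4(x)\tilde\kappa=\zeta_4(x)-\sum_{D\in\cC}h_D(x)\zeta_D(x),\qquad h_D(x)=\frac{u_4(x)u_D(x^\ast)}{u_D(x)}\,h_D .
\]
By the choice of $x^\ast$, the $h_D(x)$ are polynomials. Taking derivatives with respect to the $\zeta_j(x)$, we define
\[
\phi(v)=\partial_3\partial_4(\tilde\kappa(x)v),\qquad\phi'(v')=\partial_1\partial_2(\tilde\kappa(x)v')
\]
for $v\in\K_\nu(x)$ and $v'\in\K_\lambda(x)$. Both maps anticommute with the differentials. The map $\phi$ satisfies \eqref{eqphi}. It is $u_3(x)^{-1}$ times an operator which is independent of $x$, so it commutes with the moves, as for slides. Hence $\phi$ represents both $\cE_{\nu\lambda}$ and $\cE_{\lambda\nu}^\dagger$, up to scalars which are independent of $w$. Furthermore,
\[
\langle\phi(v),v'\rangle=\pm(-1)^{|v|}\langle v,\phi'(v')\rangle ,
\]
with a sign $\pm$ which depends only on $\lambda$ and $\nu$. This holds because both sides compute the coefficient of the product of all $r+2$ generators in $\tilde\kappa(x)vv'$. So $\phi'$ is the transpose of $\phi$ up to sign, and by Lemma \ref{lemdual} it represents $\cE_{\lambda\nu}$.

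The two arrows are thus given by the formulae in Definition \ref{defN}, with $\kappa$ replaced by $\zeta_4-\sum_D\bar h_D\zeta_D$, where $\bar h_D$ is the constant term of $h_D(z)$. Call $D$ \emph{relevant} if the term $\zeta_D$ can send an allowed monomial to an allowed monomial. By comparing the directions which are required at the endpoints, we find the following.
\begin{itemize}
\item A common cap $D$ can be relevant only if $D$ and $C_4$ are free.
\item The cap $C_2$ can be relevant only if $a$ and $c$ are unmarked.
\item The cap $C_1$ can be relevant only if $b$ and $d$ are unmarked.
\end{itemize}
We have to choose \eqref{eqh} so that, for relevant $D$, the scalar $\bar h_D$ is $1$ if $\zeta_D$ occurs in $\kappa$ and $0$ if it does not.

Suppose that $C_4$ is not free. Then at most one cap is relevant, and by symmetry we can assume it is $C_2$. Since $a$ and $c$ are unmarked, $h_2(z)=h_2$, and this polynomial has degree $d_4-d_2=\delta_4-\delta_2$ in the $y_i$. So $\bar h_2=0$ if $\delta_2\ne\delta_4$. If $\delta_2=\delta_4$, we have
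\[
f_4=f_2+\sum_{l\ge1}e_l(Y_4\setminus Y_2)\,e_{d_4-l}(Y_2).
\]
In this case $|Y_4\setminus Y_2|$ is the number of caps in $\cC$ to the left of $c$. By Lemma \ref{lemsym}, the sum lies in the ideal which belongs to these caps. So we can take $h_2=1$.

Suppose that $C_4$ is free. Then all relevant $D$ are free and satisfy $h_D(z)=h_D$. By Lemma \ref{lemadm}, we have $d_D(x^\ast)\ge1$ for all $D\in\cC$. Let $I$ be the ideal generated by the $f_D(x^\ast)$ with $D\in\cC$. We compute modulo $\fm I$ and modulo the elements $u_D(x^\ast)f_D$ for which $D$ is not free. Put $j=d_4$. Lemma \ref{lemsym}(ii) gives
\[
f_4=e_j(Y_4)\equiv\sum_{D\text{ maximal in }\cC}e_j(Y_D(x^\ast)),\qquad\text{with }j\ge d_D(x^\ast).
\]
If $D$ is free and $d_D=j$, its term is $f_D$. In all other cases $j>d_D$, and expanding in the moving variables shows that the term is congruent to $e_j(Y_D)$. We then apply Lemma \ref{lemsym}(ii) to $e_j(Y_D)$ and the caps under $D$, and continue in this way. The result is $f_4\equiv\sum f_D$, summed over the caps which are maximal among the free caps in $\cC$ with $d_D=j$. For a free cap, $d_D=j$ is equivalent to $\delta_D=\delta_4$. So these are exactly the free caps of $\lambda$ which occur in $\kappa$.
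\end{proof}

\section{Generalised Kac modules and generic weights}\label{secapp}

Let $w$ be alternating. The multiplicity of $L_\lambda$ in the socle of $\Gamma_k(w)$ is the dimension of the joint kernel of the arrows leaving $N_\lambda^k(w)$. Its multiplicity in the top is the codimension of the sum of the images of the arrows entering $N^k_\lambda(w)$. As every arrow lowers the length $|A|$ of a monomial by one, we also obtain the following bound.

\begin{corollary}
The length of monomials defines a filtration of $\Gamma_k(w)$ with semisimple layers. In particular, the Loewy length of $\Gamma_k(w)$ is at most $r+1$.
\end{corollary}

In degree zero the answer becomes purely combinatorial. Let $i(\lambda)$ be the number of inward caps of $\lambda$. Let $\Omega(w)$ be the set of admissible $\lambda$ with
\[
\ell(w)+\sum_{C\text{ inward}}\delta_C=\sum_{C\text{ not inward}}\delta_C .
\]

\begin{theorem}
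For every Borel subalgebra, the generalised Kac module $K_\mu^{(\fb)}=\Gamma_0(w)$ is multiplicity free, with composition factors $L_\lambda$ for $\lambda\in\Omega(w)$. Its radical layers are the level sets of the function $i$. Its submodules correspond to the subsets of $\Omega(w)$ which contain, together with $\alpha$, every adjacent $\beta\in\Omega(w)$ with $i(\beta)=i(\alpha)+1$.
\end{theorem}
\begin{proof}
Free caps have $\delta_C>0$. So $N_\lambda(w)$ has a unique monomial of least degree, namely the one which contains all free caps. There is no cohomology in negative degrees, and the first claim follows.

An arrow $\alpha\to\beta$ within $\Omega(w)$ can be non-zero only if $i(\beta)=i(\alpha)+1$. We prove the converse, which is clear for slides. For a saddle, the two monomials agree on the common caps. Let $A\subset\{C_3,C_4\}$ and $A'\subset\{C_1,C_2\}$ be their remaining parts, whose sizes differ by one. Assume that $C_4\notin A$; the other case follows in the same way by passing to complements. We have $\delta_4=\delta_1+\delta_2+\delta_3$. Equality of the degrees therefore forces $\delta_D=0$ for $D\in A'$, and $\delta_3=0$ if $A=\emptyset$.

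If $A=\{C_3\}$ and $A'=\emptyset$, the term $\zeta_4$ of $\kappa$ connects the two monomials. If $A=\emptyset$ and $A'=\{C_1\}$, then $\delta_2=\delta_4$ and the term $\zeta_2$ connects them. The case $A'=\{C_2\}$ is symmetric. If $A=\{C_3\}$ and $A'=\{C_1,C_2\}$, the monomials can both be allowed only if $a$ and $b$ are unmarked, which contradicts $\delta_1=0$. This determines the submodules. The radical layers follow, since the top is simple.
\end{proof}

Every finite dimensional highest weight module is a quotient of some $K^{(\fb)}_\mu$, and hence is multiplicity free. Next we consider weights away from the walls.

\begin{corollary}
Assume that no letter of $w$ is repeated, and that any two marked sites are separated by at least two unmarked non-core sites. Then $\Gamma_k(w)=0$ for $k\ne\ell(w)$. The composition factors of $\Gamma_{\ell(w)}(w)$ are given by the $2^r$ diagrams in which each marked site is joined to one of its two non-core neighbours. The submodules correspond to the sets of such diagrams which are closed under replacing an outward cap by the inward cap at the same marked site. In particular, the top and the socle are simple.
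\end{corollary}
\begin{proof}
In an admissible diagram, a cap with $n_C=0$ joins a marked site to a neighbour. A minimal cap with $n_C>0$ would need a marked endpoint, and this endpoint would be too close to a marked site under the cap. So we are left with the $2^r$ diagrams in the statement. They have $\delta_C=0$ for all caps, and they are related only by slides.
\end{proof}

In the top, a marked site $c$ is a left endpoint if $c^+$ precedes $c^-$ in $w$, and a right endpoint otherwise. For generic weights, this top is therefore the simple quotient which \cite[Theorem 7.1]{Co} describes by the star action.

We end with an example which shows that the correction terms in $\kappa$ cannot be removed by a change of basis.

\begin{proposition}
For $\gl(4|4)$ and $w=2^-2^+4^+4^-5^-5^+7^+7^-$, the module $\Gamma_6(w)$ is not a direct sum of multiplicity free modules.
\end{proposition}
\begin{proof}
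We write $ab$ for the cap $(a,b)$. For $\nu=\{18,27,36,45\}$, all $\delta_C$ equal $\hf$, and $N^6_\nu(w)$ has basis $v=\zeta_{18}\zeta_{45}$ and $v'=\zeta_{36}\zeta_{45}$. The arrow to $\{18,23,45,67\}$ has kernel $\C v$. The arrow to $\{18,27,34,56\}$ has kernel $\C v'$. The arrow from $\{12,36,45,78\}$ has $\kappa=\zeta_{18}-\zeta_{36}$, so its image is $\C(v-v')$. An endomorphism of $\Gamma_6(w)$ preserves these three lines, so it acts on $N_\nu^6(w)$ by a scalar. Both copies of $L_\nu$ thus lie in the same indecomposable summand.
\end{proof}

\appendix
\section{Symmetric polynomials and configurations}\label{app}

\begin{lemma}\label{lemsym}
Let $\cC$ be a set of caps of a cap diagram which contains, with any cap, all caps under it. Let $x$ be a configuration and $I=(f_C(x)\mid C\in\cC)$. Let $Y$ be a set of variables which contains $Y_C(x)$ for all $C\in\cC$, and let $j>|Y|-|\cC|$.
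\begin{enumerate}
\item[(i)] We have $e_j(Y)\in I$.
\item[(ii)] Assume $d_C(x)\ge1$ for all $C\in\cC$. Then $j\ge d_C(x)$ for the maximal caps $C$ in $\cC$, and $e_j(Y)\equiv\sum_{C\text{ maximal}}e_j(Y_C(x))$ modulo $\fm I$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $|\cC|$. Let $C$ run over the maximal caps, and let $Y_0$ be the complement in $Y$ of the union of the $Y_C(x)$. Then
\[
|Y|-|\cC|=|Y_0|+\sum_C(d_C(x)-1),\qquad e_j(Y)=\sum e_{j_0}(Y_0)\prod_Ce_{j_C}(Y_C(x)),
\]
where the last sum is over $j_0+\sum_Cj_C=j$. In each non-zero term, some $j_C$ is at least $d_C(x)$. If $j_C=d_C(x)$, the corresponding factor is $f_C(x)$. If $j_C>d_C(x)$, it lies in $I$ by induction, applied to the caps strictly under $C$. This proves (i). Under the assumption of (ii), we have $j>|Y_0|$ and $j\ge d_C(x)$, and every term with two positive indices lies in $\fm I$.
\end{proof}

\begin{lemma}\label{lemconn}
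Let $\Sigma$ be a finite non-empty set of configurations defined by conditions of two kinds: lower bounds on the number of points between two sites, and prescribed numbers of points to the left of a site. Then $\Sigma$ is connected by moves. Any two paths in $\Sigma$ with the same ends are related by squares of moves in $\Sigma$ and by cancelling reverse moves.
\end{lemma}
\begin{proof}
Encode $x$ by the function $q_x$, where $q_x(c)$ is the number of points to the left of $c$. A move changes one value of $q_x$ by one. The conditions, including monotonicity, have the form $q(c)-q(c')\ge p$ with $c'<c$, or $q(c)=p$. So $\Sigma$ is closed under pointwise minima and has a least element $x_0$. If $x\ne x_0$, lowering $q_x$ by one at the leftmost site where it differs from $q_{x_0}$ preserves all conditions. So there is a descending path from $x$ to $x_0$. Two different descending moves from $x$ are completed to a square by the minimum of their targets. By induction, all descending paths from $x$ to $x_0$ are related by squares, which implies the last claim.
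\end{proof}

\end{document}
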